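\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm,indentfirst}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}[lemm]{Proposition}
\newtheorem{theo}[lemm]{Theorem}
\newtheorem{defi}[lemm]{Definition}
\newtheorem{ques}{Question}
\newtheorem{prob}{Problem}
\newenvironment{demo}[1][Proof]{\noindent{\bf #1~: }}{\hfill$\Box$\medskip}

\def\RR{{\mathbb R}} \def\ZZ{{\mathbb Z}}
\def\cC{{\cal C}} \def\cD{{\cal D}} \def\cO{{\cal O}} \def\cP{{\cal P}}
\def\cU{{\cal U}} \def\cV{{\cal V}} \def\PH{{\cal PH}}
\def\Diff{\operatorname{Diff}} \def\Int{\operatorname{Int}}
\def\eps{\varepsilon} \def\tg{\tilde g}

\begin{document}

\title{On the finiteness of attractors with a strong unstable direction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

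\begin{abstract}
We consider diffeomorphisms having a strong unstable bundle on an attracting set, with no assumption on the remaining directions. For a $C^1$-open and dense set of them, we prove that the stable manifolds of finitely many hyperbolic periodic orbits are dense in the basin. Hence there are finitely many quasi attractors. For $C^1$-generic diffeomorphisms, each of them is a homoclinic class which attracts the generic points of a neighborhood. This solves two problems of Bonatti, Li and Yang for such systems in the $C^1$ topology. It also extends the finiteness theorem of Crovisier, Potrie and Sambarino to centers of any dimension, where homoclinic tangencies may occur.
\end{abstract}

\section{Introduction}

The first thing one wants to know about a dynamical system is where most orbits go. For hyperbolic diffeomorphisms the answer is complete. There are finitely many attractors and the union of their basins is dense. Each attractor is the homoclinic class of a periodic orbit, whose stable manifold is dense in the basin. Thom \cite{T} hoped that finitely many attractors would govern almost every system. This fails in two ways:
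\begin{itemize}
\item there are locally generic diffeomorphisms with infinitely many sinks \cite{N};
\item there are locally generic diffeomorphisms with no topological attractor at all, as shown by Bonatti, Li and Yang \cite{BLY}; see also \cite{Po}.
\end{itemize}

The second failure may be blamed on the definition. A \emph{quasi attractor} \cite{H} is a chain recurrence class with a basis of neighborhoods which are attracting regions. The examples of \cite{BLY} have finitely many quasi attractors, and $C^1$-generically these attract the generic points. This led the authors of \cite{BLY} to call \emph{residual attractor} a chain recurrence class which is the $\omega$-limit set of the generic points of some attracting region containing it. Their Problems 1 and 2 ask whether this notion restores the hyperbolic picture.

\begin{ques}\label{q.main}
Does a generic diffeomorphism have a residual attractor? Do its generic points converge to residual attractors? Is every residual attractor a homoclinic class?
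\end{ques}

For $C^1$-generic diffeomorphisms, generic points converge to quasi attractors \cite{MP,BC}. There may however be uncountably many of these, containing no periodic orbit \cite{BD}. The positive results that we know avoid homoclinic tangencies. Far from tangencies, generic quasi attractors are homoclinic classes \cite{Y}. If heterodimensional cycles are also excluded, they are hyperbolic and finite in number \cite{CPu}. Crovisier, Potrie and Sambarino \cite{CPS} proved that there are finitely many quasi attractors for an open and dense set of partially hyperbolic diffeomorphisms \emph{with one-dimensional center}. Crovisier and Potrie \cite{CPo} have recently refined this description, under the same hypothesis.

These results do not cover the setting in which Question~\ref{q.main} arose. The examples of \cite{BLY} have a two-dimensional center-stable bundle with robust tangencies, and their only uniform structure is a strong unstable bundle. We show that this structure is enough.

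\medskip

Let $M$ be a closed manifold of dimension $d$. An invariant compact set has a \emph{strong unstable bundle} if it has a dominated splitting $E\oplus E^u$ into non-trivial bundles, with $E^u$ uniformly expanded. Nothing is required of $E$. For a compact set $V\subset M$, we write
$$\Lambda_f(V)=\bigcap_{n\in\ZZ}f^n(V),\qquad V^+_f=\bigcap_{n\geq 0}f^{-n}(V).$$
Let $\PH(V)\subset\Diff^1(M)$ be the open set of those $f$ for which $\Lambda_f(V)$ has a strong unstable bundle. In the main cases, $V$ is $M$ or the closure of an attracting region, and then $V_f^+=V$.

\begin{theoremalph}\label{t.A}
For every compact set $V\subset M$ there is an open and dense subset $\cO(V)$ of $\PH(V)$ with the following property. Each $f\in\cO(V)$ has hyperbolic periodic orbits $P_1,\dots,P_n$ and a $C^1$-neighborhood $\cV$ such that, for every $g\in\cV$, the set
$$W^s(P_{1,g})\cup\dots\cup W^s(P_{n,g})$$
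meets every non-empty open subset of $V_g^+$. Here $P_{i,g}$ is the continuation of $P_i$.
\end{theoremalph}

\begin{theoremalph}\label{t.B}
Every $f\in\cO(V)$ has finitely many quasi attractors in the interior of $V$, and each of them contains one of the orbits $P_i$. In particular, the partially hyperbolic diffeomorphisms of $M$, with center of any dimension, contain a $C^1$-open and dense subset whose elements have finitely many quasi attractors.
\end{theoremalph}

For generic diffeomorphisms, this answers the three parts of Question~\ref{q.main} wherever there is a strong unstable bundle.

\begin{theoremalph}\label{t.C}
There is a residual subset of $\Diff^1(M)$ whose elements $f$ satisfy the following.
\begin{itemize}
\item Every invariant compact set with a strong unstable bundle has a neighborhood containing at most finitely many quasi attractors.
\item Every quasi attractor with a strong unstable bundle is a homoclinic class and a residual attractor.
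\item If $U$ is an attracting region and $\Lambda_f(\overline U)$ has a strong unstable bundle, then the generic points of $U$ converge to finitely many residual attractors, all of them homoclinic classes.
\end{itemize}
\end{theoremalph}

By \cite{BLY}, one cannot replace quasi attractors by topological attractors in these statements. By \cite{N,BD}, finiteness fails if the hypothesis is simply removed. We do not settle Question~\ref{q.main} without a strong unstable bundle, nor in the $C^r$ topology for $r>1$; see Section~\ref{s.end}.

\subsection{Organization of the paper}

The proof of Theorem~\ref{t.A} has three steps.

In Section~\ref{s.random} we perturb the diffeomorphism in tiny balls placed at random. This single perturbation acts as a Franks lemma for all unstable curves at once: each curve contains arcs along which the derivative has been changed in any prescribed way. A perturbation which is met by all unstable leaves was already the main tool of \cite{CPS}, where it is built by hand in order to break joint integrability.

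In Section~\ref{s.tree} we prescribe these changes by the rotation method of Millionshchikov \cite{Mi}, which comes from linear differential equations. Every open set then contains a Cantor set of points along whose orbits there is a dominated splitting into $d$ lines, whatever tangencies exist elsewhere.

In Sections~\ref{s.steer} and~\ref{s.density} we treat the lines one at a time. If the first $j$ lines are expanded, the iterates of the open set contain $j$-discs of uniform size. If the next line is contracted on average, these discs cross the stable manifold of a periodic orbit. Otherwise a finer perturbation makes that line expanding too, which cannot go on indefinitely. For a one-dimensional center, a related alternative appears in \cite{CPo}, in terms of the property SH of \cite{PS}. The selection of orbits in Section~\ref{s.steer} is in the spirit of Schmidt's games \cite{S}.

Section~\ref{s.attractors} deduces Theorems~\ref{t.B} and~\ref{t.C}, and Section~\ref{s.end} discusses what remains open.

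\section{Notations, definitions and preliminaries}

\subsection{Attracting regions and generic diffeomorphisms}

An \emph{attracting region} is an open set $U$ with $f(\overline U)\subset U$. Distinct quasi attractors are disjoint. We use two properties of $C^1$-generic diffeomorphisms, both from \cite{BC}:
\begin{itemize}
\item[(G1)] the chain recurrence class of a periodic orbit is its homoclinic class;
\item[(G2)] for $x$ in a residual subset of $M$, the set $\omega(x)$ is a quasi attractor.
\end{itemize}

\subsection{The unstable cone field}\label{ss.cones}

Until the end of Section~\ref{s.density} we fix a $C^\infty$ diffeomorphism $f\in\PH(V)$, and we put $k=\dim E^u$. Such $f$ are dense, so it is enough to find, arbitrarily close to $f$, a non-empty open set on which the conclusion of Theorem~\ref{t.A} holds.

We use a smooth adapted metric \cite{Go}. There are compact neighborhoods $W_0\subset\Int W$ of $\Lambda_f(V)$, a field $\cC^u$ of narrow closed cones on $W$, constants $1<\lambda<\Gamma$, and a $C^1$-neighborhood $\cU$ of $f$, with the following standard properties for all $\tg\in\cU$.
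\begin{itemize}
\item $\|D\tg^{\pm1}\|\leq\Gamma$, and some iterate of $V^+_{\tg}$ is contained in $W_0$.
\item If $x,\tg(x)\in W$, then $D\tg$ maps $\cC^u(x)$ into $\cC^u(\tg(x))$ and expands its vectors by at least $\lambda$.
\item Let $D$ be a round $k$-disc tangent to $\cC^u$ whose first $t$ iterates are small and lie in $W$. Then the preimage in $D$, under $\tg^t$, of a set of diameter $\delta$ has intrinsic diameter at most $2\delta$.
\item If the first $n$ iterates of $x$ under $f$ lie in $W$, then the images by $Df^n$ of the $k$-planes in $\cC^u(x)$ make mutual angles which tend to $0$, uniformly, as $n\to\infty$.
\end{itemize}
A non-empty open set is \emph{trapped} for $\tg$ if its forward orbit lies in $W_0$. Every non-empty open subset of $V^+_{\tg}$ has a trapped iterate.

We identify the tangent spaces at nearby points by parallel transport. The length of an arc $I$ is denoted by $|I|$.

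\subsection{Frames in general position}

A \emph{frame} is an orthonormal basis $e=(e_1,\dots,e_d)$. For a linear isomorphism $A$ between Euclidean spaces, let $A\cdot e$ be the frame obtained from $(Ae_1,\dots,Ae_d)$ by the Gram--Schmidt process. In the frames $e$ and $A\cdot e$, the matrix of $A$ is upper triangular with positive diagonal entries $a_i(A,e)$. They satisfy
\begin{equation}\label{e.mult}
a_i(A'A,e)=a_i(A',A\cdot e)\,a_i(A,e),\qquad \|A^{-1}\|^{-1}\leq a_i(A,e)\leq\|A\|.
\end{equation}
The frame $e$ is \emph{$c$-good for $A$} if $a_i(A,e)\geq c\,a_{i+1}(A,e)$ for all $i<d$.

\begin{lemm}\label{l.general}
For every $\eps'>0$ there are $c,\alpha>0$ such that, for every $A$, each ball of radius $\eps'$ in the space of frames contains the center of a ball of radius $\alpha$ made of frames which are $c$-good for $A$.
\end{lemm}
\begin{demo}
Composing with isometries, we may assume that $A$ is diagonal, with entries $\sigma_1\geq\dots\geq\sigma_d>0$. Let $m_i(e)$ be the leading principal minor of order $i$ of the orthogonal matrix $e$. Then
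$$|m_i(e)|\,\sigma_1\cdots\sigma_i\leq |Ae_1\wedge\dots\wedge Ae_i|=a_1\cdots a_i\leq\sigma_1\cdots\sigma_i.$$
The set where one of the minors vanishes is closed and nowhere dense in $O(d)$. By compactness, there are $c_0,\alpha>0$ such that each $\eps'$-ball contains the center of an $\alpha$-ball on which all $|m_i|\geq c_0$. There $c_0\sigma_i\leq a_i\leq\sigma_i/c_0$, so we can take $c=c_0^2$.
\end{demo}

\subsection{Two classical results}

\begin{theo}[Local lemma \cite{EL}]\label{t.LLL}
Consider finitely many events, each depending on some of a family of independent random variables. Assume that each event has probability at most $p$ and shares variables with at most $D\geq1$ other events. If $4pD\leq1$, then with positive probability none of the events occurs.
\end{theo}

The next statement is Katok's closing lemma, together with the convergence of stable manifolds which comes with it \cite{K,KM}.

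\begin{theo}\label{t.katok}
Let $\mu$ be an ergodic measure of a $C^2$ diffeomorphism, with no zero Lyapunov exponent. For $\mu$-almost every $x$, there are hyperbolic periodic points $p_n\to x$, with the same stable dimension as $\mu$, and discs $D_n\subset W^s(p_n)$ of that dimension, which converge in the $C^1$ topology to a disc centered at $x$ and tangent at $x$ to the stable space.
\end{theo}

\section{A perturbation by balls placed at random}\label{s.random}

\subsection{Colored balls}

Put $b=d^2+2$ and $C_0=8^d$. We fix a large constant $R_0$, depending only on $d$ and $\lambda$. We put $R=(b+1)R_0$ and fix $m$ with $\lambda^{-m}R\leq\frac14$. The perturbation depends on a size $\eps>0$, a large integer $T$ and a small scale $r$. We write
$$S=T^2,\qquad \rho=Rr.$$

A \emph{color} at a point $y$ consists of an endomorphism $B$ of $T_yM$ with $\|B-I\|\leq\eps$ and, optionally, a frame at $y$ called the \emph{mark}. Two colors are \emph{$\eta$-close} if their endomorphisms are $\eta$-close, and either neither has a mark or they have $\eta$-close marks. A \emph{configuration} is a finite set of points, the \emph{centers}, each with a color. It is \emph{sparse} if every ball of radius $Sr$ contains at most $C_0$ centers.

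Fix a smooth function $\chi$ equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. A center $y$ defines a diffeomorphism $h_y$, supported in the ball of radius $3r$ at $y$ and given in normal coordinates by
$$h_y(v)=v+\chi(|v|/r)\,(B-I)v.$$
Let $h$ be the composition of all the $h_y$, in any order, and put
$$g=f\circ h.$$
For a sparse configuration, each point is moved by at most $C_0$ of the $h_y$. So $h$ is $O(\eps)$-close to the identity in the $C^1$ topology and $O(r)$-close in the $C^0$ topology, with constants independent of $T$. In particular, for small $\eps$ and $r$, the map $g$ lies in $\cU$ and is as close to $f$ as we wish.

In Sections~\ref{s.random} and~\ref{s.tree}, $\tg$ denotes a diffeomorphism close to $g$. We write $o(1)$ for quantities which become uniformly small when, all other constants being fixed, $r$ is taken small and then $\tg$ is taken close to $g$. Note that the $f$-orbit of a point of a set trapped for $\tg$ stays in $W$ for any number of iterates fixed in advance.

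\subsection{Visiting prescribed colors}

\begin{prop}\label{p.random}
Fix $\eps$, an integer $N\geq1$ and $\eta\in(0,1)$. For every large $T$ there is $\zeta>0$ such that, for every small $r$, some sparse configuration has the following property, where $T'=T-N-m$.

Let $\gamma$ be a curve of length $R_0r$ starting at a point $x$ with $x,\dots,f^T(x)\in W$. Assume that its tangent vectors make angles at most $\zeta$ with a unit vector $v\in\cC^u(x)$. Prescribe a color at each point $f^t(x)$, $T'\leq t<T'+N$. Then $\gamma$ contains a point $z$ such that:
\begin{itemize}
\item[(a)] for $0\leq t<T'$, the point $f^t(z)$ is at distance more than $5r$ from all centers;
\item[(b)] for $T'\leq t<T'+N$, it is within $\eta r$ of a center whose color is $\eta$-close to the prescribed one, and at distance more than $3\rho$ from all other centers;
\item[(c)] for $T'+N\leq t<T$, it is at distance more than $3\rho$ from all centers.
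\end{itemize}
\end{prop}

\begin{demo}
\emph{The random configuration.} Let $X$ be a maximal $Sr$-separated subset of $M$. For each $p\in X$, independently, choose a center $y_p$ uniformly in $B(p,2Sr)$. Choose its endomorphism uniformly, and give it, with probability $\frac12$, a uniformly distributed mark. The set $X(x)=X\cap B(x,3Sr)$ has at most $C_0$ elements and contains every $p$ with $y_p\in B(x,Sr)$. So every outcome is sparse.

\medskip
\emph{One segment.} Fix $x$, $v$ and the prescribed colors. Let $\gamma\colon[0,1]\to M$ be the geodesic of length $R_0r$ leaving $x$ in the direction $v$. Let (a$'$), (b$'$), (c$'$) be the conditions above with $5r$, $\eta$, $3\rho$ replaced by $6r$, $\eta/2$, $4\rho$. We claim that, for large $T$, the probability that no point of $\gamma$ satisfies them is at most $\exp(-\lambda^{T/2})$.

Put $\ell_t=R_0r\,|Df^t(v)|$, so that $\ell_{t+1}\geq\lambda\ell_t$. For $t\leq T$,
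\begin{equation}\label{e.affine}
d\big(f^t\gamma(s),f^t\gamma(s')\big)=(1+o(1))\,\ell_t\,|s-s'|.
\end{equation}
Let $n=\lceil\ell_{T'}/r\rceil\geq\lambda^{T'}$. The \emph{test points} are the points $\gamma(i/n)$, $1\leq i\leq n$. We call the times $t<T'$ \emph{early} and the times $T'\leq t<T$ \emph{late}. Below, $C$ denotes constants depending only on $d$ and $\lambda$.

At an early time $t$, at most $C(1+\ell_t/(Sr))$ centers are within $6r$ of $f^t(\gamma)$. Each of them is within $6r$ of the images of at most $Cnr/\ell_t$ test points. So, \emph{for every outcome}, the proportion of test points which violate (a$'$) is at most
$$C\sum_{t<T'}\Big(\frac r{\ell_t}+\frac1S\Big)\leq\frac C{R_0}+\frac CT\leq\frac14 .$$

Discard a test point $z$ if $X(f^t(z))$ meets $X(f^{t'}(z))$ for some $t<t'$ with $t'$ late. If this happens with the same $t,t'$ for $\gamma(s)$ and $\gamma(s')$, then \eqref{e.affine} and the triangle inequality give
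$$(1-o(1))\,\ell_{t'}|s-s'|\leq(1+o(1))\,\ell_t|s-s'|+12Sr,$$
and hence $|s-s'|\leq CS/n$. So at most $CT^2S\leq n/4$ test points are discarded.

For a remaining test point $z$, let $X_e(z)$ and $X_l(z)$ be the unions of the sets $X(f^t(z))$ over the early and the late times. They are disjoint. Draw an arrow from $z$ to $z'\neq z$ if $X_e(z)\cup X_l(z)$ meets $X_l(z')$. At a given late time $t$, an element of $X$ belongs to $X(f^t(z'))$ for at most $CS$ test points $z'$. So at most $\Delta=\lceil CT^2S\rceil$ arrows leave each point. The remaining test points can therefore be divided into $2\Delta+1$ classes, with no arrow inside a class. This division does not depend on the outcome.

Fix a class $Z$, and condition on the variables attached to the points of $X$ outside $\bigcup_{z\in Z}X_l(z)$. This determines which $z\in Z$ satisfy (a$'$). The events ``$z$ satisfies (b$'$) and (c$'$)'', for $z\in Z$, remain independent. Each has probability at least
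$$\pi=c(\eps,\eta,N,m)\,S^{-dN}>0.$$
Indeed, at a time of (b$'$), some $p\in X$ is within $Sr$ of $f^t(z)$. Its center has the required position and color with probability at least a constant times $S^{-d}$. Each other center concerned is far enough with probability at least $\frac12$, and different late times involve disjoint variables.

In every outcome, at least $n/2$ remaining test points satisfy (a$'$), so some class contains at least $n/(4\Delta+2)$ of them. The probability of failure is thus at most
$$(2\Delta+1)\exp\Big(-\frac{\pi n}{4\Delta+2}\Big).$$
Since $\Delta$ and $1/\pi$ are polynomial in $T$ and $n\geq\lambda^{T-N-m}$, the claim follows.

\medskip
\emph{All curves.} Put $\zeta=\eta\Gamma^{-T}/(100R)$. Choose a maximal $\zeta$-separated set of pairs $(x,v)$ as in the statement, distances in $M$ being measured in units of $r$. For each pair, choose an $\eta/4$-dense set of prescriptions of colors, of cardinality independent of $T$ and $r$. This gives finitely many failure events.

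The event attached to $(x,v)$ depends only on the points of $X$ within $\Gamma^T\rho+3Sr$ of $x,\dots,f^{T-1}(x)$. So it shares variables with at most $\exp(O(T))$ other events, uniformly in small $r$. By Theorem~\ref{t.LLL}, for large $T$, some configuration avoids all the failure events.

Finally, a curve as in the statement stays, for $T$ iterates, within $\eta r/2$ of one of the chosen segments. So (a$'$)--(c$'$) on that segment give (a)--(c) on the curve.
\end{demo}

\subsection{Almost straight curves}

\begin{lemm}\label{l.flat}
Let $T$ be large and let $\zeta'>0$. Suppose that $r$ is small, the configuration is sparse and $\tg$ is close to $g$. Then every trapped open set has an iterate containing a curve of length $2\rho$, tangent to $\cC^u$, whose tangent vectors make mutual angles less than $\zeta'$.
\end{lemm}

\begin{demo}
Choose $n_0$ such that $\lambda^{n_0}\geq4p$, where $p=C_0n_0+1$. We may assume that $R>24p$ and $S>\Gamma^{n_0}R+3$.

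Let $D$ be a $k$-disc of radius $\rho$, tangent to $\cC^u$ and contained in a trapped set. For each $t<n_0$, the disc $\tg^t(D)$ meets at most $C_0$ of the balls $B(y,3r)$ around the centers. The preimages in $D$ of these balls are fewer than $p$ sets, each of diameter at most $12r$. The disc $D$ contains $p$ discs of radius $\rho/(4p)$ at mutual distances at least $\rho/(2p)>12r$, so one of them avoids all these sets. Its $n_0$-th iterate contains a disc of radius $\rho$, and we can repeat the argument.

Every trapped open set has an iterate containing such a disc $D$. So, for any $n_1$, it has an iterate containing a disc $D'$ of radius $\rho$ whose last $n_1$ preimages avoid the support of $h$. On $\tg^{-n_1}(D')$, we have $D\tg^{n_1}=Df^{n_1}(x)+o(1)$ for a single point $x$. If $n_1$ is large, the last property in Section~\ref{ss.cones} shows that the tangent planes of $D'$ make mutual angles much smaller than $\zeta'$. Take the curve in $D'$ which passes through the center and projects to a straight line in the tangent plane there.
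\end{demo}

\section{Domination along a tree of curves}\label{s.tree}

\subsection{Choice of the constants}\label{ss.constants}

Given $\eps$, we choose the other constants in the following order.
\begin{enumerate}
\item Choose $\eps'>0$ with this property: if $\|A^{\pm1}\|\leq\Gamma^{m+1}$, then the frames $A\cdot(Qe)$, where $Q$ is an isometry with $\|Q-I\|\leq\eps$, cover the $\eps'$-ball around $A\cdot e$. Let $c,\alpha$ be given by Lemma~\ref{l.general}.
\item Choose $N\geq3$ such that
\begin{equation}\label{e.N}
\tfrac c2\,\exp\big((N-2)\eps/d\big)\,\Gamma^{-4(m+1)}\geq8.
\end{equation}
\item Choose $\eta$ small in terms of $d,\Gamma,N,m,\alpha$. In particular $\eta\leq\frac14(4\Gamma)^{-N-m}$.
\item Choose $T$ and $\zeta$ by Proposition~\ref{p.random}, with $T$ large enough for Lemma~\ref{l.flat} and $\lambda^T\geq16$.
\item Choose $\tau>0$ much smaller than $\zeta$ and $\Gamma^{-2T}$.
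\item Choose $r$ small, and take the configuration given by Proposition~\ref{p.random}.
\end{enumerate}
A frame at $x$ is \emph{good} if it is $c/2$-good for $Df^T(x)$. A \emph{marker} is a center which has a mark and is at distance more than $2\rho$ from all other centers. Near a marker, we use the normal coordinates defined by its mark.

\subsection{Charts and cones}

A frame $e$ at $x$ defines a chart
$$\psi_e(y)=\exp_x\Big(\sum_i\tau^{i-1}y_ie_i\Big),\qquad y\in\RR^d.$$
These charts make triangular matrices almost diagonal. Let $\cD(\kappa)$ be the set of matrices $\Delta+\Xi$, where $\Delta$ is diagonal and
$$\Delta_1\geq8,\qquad\Delta_i\geq4\Delta_{i+1}>0,\qquad\|\Xi\|\leq\kappa\Delta_d.$$
For $v\in\RR^d=\RR^j\times\RR^{d-j}$, write $v=(v_{\leq j},v_{>j})$. Put
$$\cC_j(s)=\{v:|v_{>j}|\leq s|v_{\leq j}|\},\qquad\cC_j=\cC_j(1).$$
A direct computation shows that, for every $j<d$,
\begin{equation}\label{e.cones}
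A\in\cD(1/8)\quad\Longrightarrow\quad A\big(\cC_j(2)\big)\subset\cC_j(2/3).
\end{equation}

A \emph{framed curve} is a curve $\gamma$ of length $2\rho$, tangent to $\cC^u$, with a good frame $e$ at its midpoint, such that $\psi_e^{-1}(\gamma)$ is tangent to $\cC_1$. Its tangent vectors make angles at most $2\tau$ with $e_1$.

Suppose that a neighborhood $\cV_1\subset\cU$ of $g$ and a number $s_0>0$ are given. Two frames $e,e'$ at points $x,x'\in W$ are \emph{linked} if $d(g^T(x),x')\leq r$ and, for \emph{every} $\tg\in\cV_1$, the derivative of $\psi_{e'}^{-1}\circ\tg^T\circ\psi_e$ belongs to $\cD(1/10)$ on the ball of radius $s_0$. This is a closed condition on $(e,e')$.

\subsection{The children of a framed curve}

\begin{prop}\label{p.children}
If $r$ is small, there are $\cV_1$ and $s_0$ such that the following holds for every $\tg\in\cV_1$.
\begin{enumerate}
\item Every trapped open set has an iterate containing a framed curve.
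\item Let $(\gamma,e)$ be a framed curve in a trapped set, and decide whether a marker is to be visited. Then $\gamma$ contains $b$ arcs $J$, its \emph{children}, at mutual distances at least $r$, with the following properties.
\begin{itemize}
\item $\tg^T(J)$ is a framed curve, for some frame $e'$.
\item On $J$, the derivative of $\psi_{e'}^{-1}\circ\tg^T\circ\psi_e$ belongs to $\cD(1/20)$. For $z\in J$, the frames $e$ and $e'$, transported to $z$ and $\tg^T(z)$, are linked.
\item For $0\leq t<T$, the arc $\tg^t(J)$ is at distance more than $3r$ from all markers, except for $t=T'$ when a marker is to be visited. In that case $\tg^{T'}(J)$ is within $r$ of a marker, and along it each coordinate varies with speed at least $1/(2\sqrt d)$.
\end{itemize}
\end{enumerate}
\end{prop}

\begin{demo}
We begin with item 2. Let $x$ be the midpoint of $\gamma$, and let $e(t)=Df^t(x)\cdot e$.

\medskip
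\emph{The prescribed colors.} Only the color at time $T'$ may have a mark.
\begin{itemize}
\item At time $T'$ we take $B=I$. If a marker is to be visited, we take a mark in which all coordinates of $e_1(T')$ equal $1/\sqrt d$.
\item At the next $N-2$ times we take $B$ diagonal in the frame $e(t)$, with entries $\exp(-i\eps/d)$, $1\leq i\leq d$.
\item At the last time, $T-m-1$, we take for $B$ an isometry $Q$.
\end{itemize}
Let $\hat A$ be the product obtained from $Df^T(x)$ by inserting these endomorphisms. The diagonal ones do not change the frames $e(t)$. By the choice of $\eps'$, we can choose $Q$ so that $\hat A\cdot e$ is the center of an $\alpha$-ball of frames which are $c$-good for $Df^T(f^T(x))$.

Since $e$ is good, \eqref{e.mult} and \eqref{e.N} give
\begin{equation}\label{e.gap}
a_i(\hat A,e)\geq8\,a_{i+1}(\hat A,e).
\end{equation}
Indeed, each diagonal color multiplies the ratio $a_i/a_{i+1}$ by $\exp(\eps/d)$. Changing the frame during the last $m+1$ iterates divides it by at most $\Gamma^{4(m+1)}$.

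\medskip
\emph{The arcs.} Cut $\gamma$ into $2b+2$ arcs of length $R_0r$. Keep $b$ of them, no two adjacent and none at an end. In each, Proposition~\ref{p.random} gives a point $z$.

The orbits of $z$ under $f$ and $g$ agree until time $T'$. After that, their distance $d_t$ satisfies $d_{t+1}\leq2\Gamma(d_t+\eta r)$, so it stays below $r/4$ until time $T$. Let $J$ be the arc around $z$ such that $\tg^T(J)$ has length $2\rho$ and midpoint $\tg^T(z)$. The arc $\tg^t(J)$ is within $\lambda^{t-T}\rho$ of $\tg^t(z)$, and this is at most $r/4$ for $t\leq T-m$.

So, at the times of (b), the arc $\tg^t(J)$ is within $r$ of the center given by (b), where $h$ is linear in normal coordinates. At the other times it is at distance more than $3r$ from all centers. In particular, $D\tg^T$ is constant on $J$ up to $o(1)$. The statements on the distance between children and on markers follow. For the speed of the coordinates, note that $\tg^{T'}(J)$ makes an angle $O(\Gamma^{2T}\tau)+o(1)$ with $e_1(T')$.

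\medskip
\emph{The new frame.} Put $A=D\tg^T(z)$ and $e'=A\cdot e$. The first $T'$ factors of $A$ differ from those of $\hat A$ by $o(1)$. The last $N+m$ factors differ by $O(\eta)+o(1)$. By \eqref{e.mult} and the choice of $\eta$, the frame $e'$ is within $\alpha$ of $\hat A\cdot e$, and \eqref{e.gap} gives $a_i(A,e)\geq5a_{i+1}(A,e)$. It is important here that $\eta$ need not depend on $T$.

The frame $e'$ is $c$-good for $Df^T(f^T(x))$, and so it is good at $\tg^T(z)$. Also $a_1(A,e)\geq\lambda^T-O(\Gamma^T\tau)>8$.

In the charts $\psi_e$ and $\psi_{e'}$, the entry $A_{ij}$ of the triangular matrix of $A$ is multiplied by $\tau^{j-i}$. The entries above the diagonal become at most $\tau\Gamma^T$, while the diagonal entries are at least $\Gamma^{-T}$. So the derivative on $J$ belongs to $\cD(1/20)$. By \eqref{e.cones}, $(\tg^T(J),e')$ is a framed curve. By the uniform continuity of $Dg$, the transported frames are linked once $s_0$ and $\cV_1$ are small.

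\medskip
For item 1, take the curve given by Lemma~\ref{l.flat}, with $\zeta'$ much smaller than $\tau^d\Gamma^{-2T}$. Take any frame $e$ at its midpoint with $e_1$ tangent to it, and perform the construction above. We used that $e$ is good only to get \eqref{e.gap}, so the new frame $e'$ is still good. The new curve makes angles $O(\Gamma^{2T}\zeta')+o(1)<\tau^d$ with $e'_1$. Hence it is a framed curve.
\end{demo}

From now on $g$, $r$, $\cV_1$ and $s_0$ are fixed.

\begin{defi}
A \emph{chain} of $\tg\in\cV_1$ is a sequence of frames $(e^n)$, at points $z_n$, such that $z_{n+1}=\tg^T(z_n)$ and the frames $e^n,e^{n+1}$ are linked for all $n$.
\end{defi}

If diffeomorphisms in $\cV_1$ converge \emph{uniformly} to some $\tg\in\cV_1$, then any limit of chains of these diffeomorphisms is a chain of $\tg$.

\section{Steering the orbits at finer scales}\label{s.steer}

We now build perturbations which multiply the derivative by a scalar larger than $1$, while moving points arbitrarily little. This can only hold outside a grid of thin walls. We show that some orbits never meet the walls.

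\subsection{The perturbations $h_j$}

Given $\theta\in(0,\frac1{10})$, let $\phi\colon\RR\to[-1,1]$ be smooth and $1$-periodic, with $|\phi'|\leq1$, and with $\phi'=\theta$ outside the $\theta$-neighborhood of $\ZZ$. Put $\Phi(v)=(\phi(v_1),\dots,\phi(v_d))$.

For $2\leq j\leq d$, we will choose numbers $\eps_j,\delta_j>0$ and a smooth function $\beta_j\colon M\to[0,1]$, supported in the balls of radius $2r$ around the markers. Let $h_j$ be the identity outside these balls and be given in each of them by
$$h_j(v)=v+\eps_j\delta_j\,\beta_j(v)\,\Phi(v/\delta_j).$$
We put $g_1=g$ and $g_j=g_{j-1}\circ h_j$. Given a bound $\eps_*$, we say that $h_j$ is \emph{admissible} if $\eps_j\leq\eps_*$ and $\delta_j$ is small enough in terms of $g$, $\theta$ and $\beta_j$. Then
\begin{equation}\label{e.hj}
|h_j(v)-v|\leq\sqrt d\,\eps_j\delta_j,\qquad\|Dh_j-I\|\leq2\eps_j,\qquad\|D^2h_j\|\leq C_\theta\,\eps_j/\delta_j,
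\end{equation}
where $C_\theta$ depends only on $\theta$ and $d$. We take $\eps_*$ so small that all the $g_j$ lie in $\cV_1$.

The \emph{walls of level $j$} are the slabs $\{|v_i-n\delta_j|\leq2\theta\delta_j\}$, for $n\in\ZZ$ and $1\leq i\leq d$. Consider a point outside these walls, near which $\beta_j=1$. Near that point, and at all points within $\theta\delta_j$ of it near which $\beta_j=1$, we have
\begin{equation}\label{e.scalar}
Dh_j=(1+\eps_j\theta)\,I.
\end{equation}

Given an integer $q$, the \emph{marker times} are the times $nT+T'$, where $n\geq0$ is a multiple of $q$.

\begin{defi}
A chain $(e^n)_{n\geq0}$ is \emph{$j$-steered} if the orbit of $z_0$ satisfies the following. At each marker time, it is within $r$ of a marker and outside the walls of levels $2,\dots,j$. At all other times, it is at distance at least $3r$ from the markers.
\end{defi}

\begin{prop}\label{p.steer}
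There are $\theta$, $q$ and $\eps_*$, depending only on $g$, with the following property. Let $h_2,\dots,h_d$ be admissible and let $\tg$ be close enough to $g_d$. Then every framed curve in a trapped set contains uncountably many starting points of $d$-steered chains.
\end{prop}

\subsection{Bounded distortion}

Fix such a framed curve. Apply Proposition~\ref{p.children} repeatedly, visiting a marker exactly at the marker times, and pull the children back to the initial curve. This gives a tree of nested arcs, the \emph{nodes}. A node $I$ of depth $n$ has $b$ children, and $\tg^{nT}(I)$ is a framed curve. We write $I_t=\tg^t(I)$ and $\delta=\min_j\delta_j$.

\begin{lemm}\label{l.distortion}
There is $c_1\in(0,1)$, depending only on $g$, such that the following holds for any $\theta$ and $q$, if $\eps_*$ is small in terms of $\theta$ and $\tg$ is close enough to $g_d$. Let $I$ be a node of depth $n$, and let $J$ be a child of $I$ or the arc between two of its children. If $t\leq nT$ and $|I_t|\geq\delta^2$, then $|J_t|\geq c_1|I_t|$.
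\end{lemm}

\begin{demo}
Here $C$ and the constants in $O(\cdot)$ depend only on $g$. Let $i_0=\lceil t/T\rceil$. It is enough to bound
$$Q=\max_{i_0\leq i\leq n}\log\frac{|I_{iT}|}{|J_{iT}|}.$$
The term $i=n$ is at most $C$. The lengths $|I_{iT}|$ and $|J_{iT}|$ at least double when $i$ increases by one.

Let $u_i$ and $v_i$ be the chords of $I_{iT}$ and $J_{iT}$, in the chart of the $i$-th framed curve above $I$. They lie in $\cC_1$, and their norms are comparable to the lengths of the arcs.

The map from the $i$-th chart to the next is $C^1$-close to a composition of boundedly many factors. Each factor is $g$, a change of coordinates, or one of the $h_j$. The $C^1$ error $\eta'$ is as small as we wish if $\tg$ is close to $g_d$. Replace each factor by its derivative at an endpoint of the current image of $I$, except that $h_j$ is replaced by the identity when $|I_{iT}|>\delta_j$. Let $A_i$ be the resulting linear map. It differs from the true derivative by $O(\eps_*+\eta')$, so it belongs to $\cD(1/8)$. By \eqref{e.hj},
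$$u_{i+1}=A_iu_i+O(\omega_i|u_i|),\qquad v_{i+1}=A_iv_i+O(\omega_i|v_i|),$$
where
$$\omega_i=|I_{iT}|+\eta'+\eps_*\sum_j\Omega_{ij},\qquad
\Omega_{ij}=\begin{cases}C_\theta|I_{iT}|/\delta_j&\text{if }|I_{iT}|\leq\delta_j,\\ \min(1,\delta_j/|J_{iT}|)&\text{otherwise.}\end{cases}$$

Define linear forms by $\xi_n(y)=y_1$ and $\xi_i=\xi_{i+1}\circ A_i$. By \eqref{e.cones}, the kernel of $\xi_i$ meets $\cC_1(2)$ only at $0$. So $|\xi_i(w)|$ is comparable to $\|\xi_i\|\,|w|$ for $w\in\cC_1$. Hence the ratio $|\xi_{i+1}(v_{i+1})/\xi_i(v_i)|$ lies between $1/C$ and $C$ and equals $1+O(\omega_i)$. Its logarithm is therefore $O(\omega_i)$. The same holds for $u_i$. This gives
$$Q\leq C+C\sum_{i_0\leq i<n}\omega_i.$$

The lengths $|I_{iT}|$ have bounded sum. There are $O(\log(1/\delta))$ indices $i$, so we may assume that the terms $\eta'$ add up to at most $1$. For each $j$, the $\Omega_{ij}$ are bounded by two geometric series, except at the indices where $|J_{iT}|\leq\delta_j<|I_{iT}|$. At these indices $|J_{iT}|\in(\delta_j\exp(-Q),\delta_j]$, so there are at most $C(1+Q)$ of them. We obtain
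$$Q\leq C+C\eps_*(C_\theta+1+Q).$$
For small $\eps_*$, this bounds $Q$ by a constant depending only on $g$.
\end{demo}

\subsection{Proof of Proposition~\ref{p.steer}}

Put $\theta=c_1^2/(20\sqrt d)$, choose $q$ with $c_1\lambda^{qT}>1$, and then choose $\eps_*$ by Lemma~\ref{l.distortion}. By admissibility, we may assume that $\delta_j<\Gamma^{-T}r$ and $\delta_j<c_1/2$ for all $j$.

Let $t$ be a marker time and let $2\leq j\leq d$. Along a branch of the tree, the pair $(t,j)$ is \emph{due} at the first node $I$, of depth greater than $t/T$, with $|I_t|\leq\delta_j/2$. The first node of depth greater than $t/T$ has $|I_t|\geq\Gamma^{-T}\rho>\delta_j$. So Lemma~\ref{l.distortion} applies to the parent of the due node $I$, and gives
$$c_1\delta_j/2\leq|I_t|\leq\delta_j/2.$$
It follows from the choice of $q$ that, for each $j$, at most one pair $(t,j)$ is due at a given node.

Suppose that $(t,j)$ is due at $I$. By Proposition~\ref{p.children}, each coordinate is monotone along $I_t$, with speed at least $1/(2\sqrt d)$. So $I_t$ meets at most $d$ walls of level $j$, each in an arc of length at most $8\sqrt d\,\theta\delta_j<c_1^2\delta_j/2$. By Lemma~\ref{l.distortion}, the images at time $t$ of the children of $I$ are separated by arcs of length at least $c_1^2\delta_j/2$. So each of these walls meets at most one of them.

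At each node, remove the children which meet such a wall, for some pair due at that node. At most $d(d-1)$ children are removed, so at least two remain. Uncountably many branches survive, and they define distinct points. Along each branch, every pair $(t,j)$ is due at some node. So the corresponding point, with the transported frames, defines a $d$-steered chain.\hfill$\Box$

\section{Density of the stable manifolds: proof of Theorem~\ref{t.A}}\label{s.density}

\subsection{Statement of the induction}

We fix $\theta$, $q$ and $\eps_*$ as in Proposition~\ref{p.steer}, and choose $h_2,\dots,h_d$ one after the other. Given $g_j$ and an integer $L_j$, a frame $e$ at $x$ is \emph{$j$-expanding} if $Dg_j^{L_jT}(x)$ multiplies by at least $3$ the Riemannian norm of every vector in $D\psi_e(0)\,\cC_j$. This is a closed condition.

\begin{prop}\label{p.induction}
For each $j=1,\dots,d$ there are admissible $h_2,\dots,h_j$, an integer $L_j$, a neighborhood $\cV_j\subset\cV_1$ of $g_j$, and a finite set $\cP_j$ of hyperbolic periodic orbits with continuations on $\cV_j$, such that the following holds. For every $\tg\in\cV_j$ and every $j$-steered chain of $\tg$:
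\begin{itemize}
\item either $z_0$ belongs to the closure of $W^s(\cP_j,\tg)$, the union of the stable manifolds of the continuations;
\item or the frame $e^n$ is $j$-expanding for all large $n$.
\end{itemize}
\end{prop}

For $j=1$, take $L_1=1$ and $\cP_1=\emptyset$. Every frame of a chain is $1$-expanding, because $\Delta_1\geq8$ in the definition of $\cD(\kappa)$.

Assume that the proposition holds for some $j$. We may shrink the neighborhood in its statement; the notion of linked frames is not modified. A \emph{$j$-graph} of radius $s$ at a frame $e$ is the image by $\psi_e$ of the graph of a $1$-Lipschitz map from the $s$-ball of $\RR^j$ to $\RR^{d-j}$ which vanishes at $0$.

\begin{lemm}\label{l.discs}
After shrinking $\cV_j$, there is $s_j>0$ with the following property. Consider a chain of $\tg\in\cV_j$ whose frames are eventually $j$-expanding, and a neighborhood $O$ of $z_0$. Then, for all large $n$, the set $\tg^{nT}(O)$ contains a $j$-graph of radius $s_j$ at $e^n$.
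\end{lemm}

\begin{demo}
Shrink $\cV_j$ and choose $s>0$ so that, for every $j$-expanding frame $e$ and $\tg\in\cV_j$, the map $D\tg^{L_jT}$ expands by at least $2$ the cone $\cC_j$ of the chart $\psi_e$, at all points within $s$ of the base point. We also take $s$ so small that $L_j$ iterates by $\tg^T$ of these points stay in the $s_0$-balls of the charts of a chain.

At a time after which all frames are $j$-expanding, take a tiny flat $j$-graph in the iterate of $O$. By \eqref{e.cones}, its images are tangent to $\cC_j$ in these balls. Their intrinsic radius around $z_n$ doubles after every $L_j$ iterates by $\tg^T$, until it reaches $s$. Cutting the discs down to that radius, we keep it from then on. A disc tangent to $\cC_j$ with definite intrinsic radius contains a $j$-graph of definite radius.
\end{demo}

Suppose from now on that $j<d$.

\subsection{Frames captured by a periodic orbit}

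Let $K$ be the set of bi-infinite chains of $g_j$ all of whose frames are $j$-expanding. It is compact and invariant under the shift. By \eqref{e.cones} and the cone criterion \cite[Appendix B]{BDV}, the cocycle $Dg_j^T$ over $K$ has a continuous dominated splitting into lines $E_1,\dots,E_d$, numbered from the most expanded one. In the charts, $E_{\leq i}$ is contained in $\cC_i$, and $E_{>i}$ meets $\cC_i(2)$ only at $0$. The bundle $E_{\leq j}$ is uniformly expanded.

Domination gives $c_2>0$ such that, for every chain in $K$, every $L\geq1$ and every $v\in D\psi_{e^0}(0)\,\cC_{j+1}$,
\begin{equation}\label{e.c2}
|Dg_j^{LT}(v)|\geq c_2\,\big\|Dg_j^{LT}|_{E_{j+1}(z_0)}\big\|\,|v|.
\end{equation}

Let $P$ be a hyperbolic periodic orbit of $g_j$, with unstable dimension $j$. A frame $e$ is \emph{captured by $P$} if, for some $s<s_j$, the manifold $W^s(P)$ contains a disc
$$D=\psi_e\big\{(\varphi^s(w),w):w\in\RR^{d-j},\ |w|\leq s\big\},$$
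where $\varphi^s$ is $C^1$, $\|D\varphi^s\|<\frac12$ and $|\varphi^s(0)|<s/4$. This is an open condition on $e$.

Every $j$-graph of radius $s_j$ at a captured frame meets $D$. Indeed, if it is the graph of $\varphi^u$, consider the map
$$(u,w)\mapsto\big(u-\varphi^s(w),\,\varphi^u(u)-w\big)$$
on $\{|u|\leq7s/8,\ |w|\leq s\}$. It has norm at least $s/8$ on the boundary, and degree $\pm1$. So the intersection persists if the frame is slightly moved and $D$ is replaced by a \emph{uniformly} close disc.

\begin{lemm}\label{l.capture}
Let $\sigma>0$. For every large $L$, there are a finite set $\cP'$ of hyperbolic periodic orbits of $g_j$ and a compact set $G$ of frames, each captured by an orbit of $\cP'$, such that:
\begin{enumerate}
\item for every chain in $K$, either $e^n\in\Int G$ for some $0\leq n<L$, or
$$\big\|Dg_j^{LT}|_{E_{j+1}(z_0)}\big\|\geq\exp(-\sigma L);$$
\item every chain in $K$ such that $z_0$ lies on an orbit of $\cP'$ has $e^0\in\Int G$.
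\end{enumerate}
\end{lemm}

\begin{demo}
Exhaust the open set of all captured frames by compact sets $G_L\subset\Int G_{L+1}$. Suppose that item 1 fails with $G=G_L$ for infinitely many $L$. The empirical measures of the corresponding pieces of chains accumulate on an invariant measure on $K$. It gives no mass to the chains with $e^0$ captured, and the integral of $\log\|Dg_j^T|_{E_{j+1}}\|$ is at most $-\sigma$.

So there is an ergodic component $\mu$ which gives no mass to these chains and has a negative exponent along $E_{j+1}$. Its projection to $M$ is a hyperbolic measure of the smooth diffeomorphism $g_j^T$, with stable space $E_{>j}$. In the chart $\psi_{e^0}$, this space is a graph of slope less than $\frac12$ over $\RR^{d-j}$. By Theorem~\ref{t.katok}, the frame $e^0$ is captured for $\mu$-almost every chain. This is a contradiction.

So item 1 holds with $G_L$ for all large $L$. By compactness, finitely many orbits capture all the frames of $G_L$; they form $\cP'$.

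Consider a chain in $K$ with $z_0$ on an orbit $P\in\cP'$. The bundle $E_{\leq j}$ is expanded and dominates $E_{>j}$, and $P$ has unstable dimension $j$. So $E_{>j}(z_0)$ is the stable space of $P$, and $e^0$ is captured by $P$. These frames form a compact set. Adding a small compact neighborhood of it to $G_L$, we get $G$.
\end{demo}

\subsection{Proof of Proposition~\ref{p.induction}}

\emph{Choice of the perturbation.} Choose $\eps_{j+1}\leq\eps_*$ so small that $g_j\circ h_{j+1}\in\cV_j$ for any $\beta_{j+1}$, as soon as $\delta_{j+1}$ is small enough. This is possible by \eqref{e.hj}. Put
$$\sigma=\frac1{2q}\log(1+\eps_{j+1}\theta).$$
Let $L=L_{j+1}$ be a multiple of $q$, large enough for Lemma~\ref{l.capture} and such that
\begin{equation}\label{e.L}
c_2\exp(-\sigma L)\,(1+\eps_{j+1}\theta)^{L/q}=c_2\exp(\sigma L)\geq4.
\end{equation}
Take $\cP'$ and $G$ from that lemma, and put $\cP_{j+1}=\cP_j\cup\cP'$.

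By item 2 of Lemma~\ref{l.capture} and compactness, the orbits of $\cP'$ have an open neighborhood $O_1$ such that
\begin{equation}\label{e.O1}
\text{every chain in $K$ with } g_j^{T'}(z_0)\in\overline{O_1}\text{ has } e^0\in\Int G.
\end{equation}
Choose $\beta_{j+1}$ equal to $0$ on a smaller neighborhood $O_2$ of these orbits, and equal to $1$ near every point which is outside $O_1$ and within $r$ of a marker. The orbits of $\cP'$ are then hyperbolic periodic orbits of $g_{j+1}$.

We claim that the proposition holds for $j+1$ if $\delta_{j+1}$ is small enough and $\cV_{j+1}\subset\cV_j$ is a small enough neighborhood of $g_{j+1}$.

\medskip
\emph{A limit chain.} Suppose not. Take a sequence of values $\delta^\nu\to0$ of $\delta_{j+1}$, and let $g^\nu_{j+1}$ be the corresponding maps. There are diffeomorphisms $\tg_\nu\in\cV_j$, as close as we wish to $g^\nu_{j+1}$, each having a $(j+1)$-steered chain $(e^n_\nu)$ such that:
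\begin{itemize}
\item its starting point has a neighborhood $O_\nu$ disjoint from $W^s(\cP_{j+1},\tg_\nu)$;
\item for infinitely many $n$, the frame $e^n_\nu$ is not $(j+1)$-expanding.
\end{itemize}
The maps $\tg_\nu$ converge to $g_j$ uniformly on $M$, and in the $C^1$ topology on $O_2$.

By the induction hypothesis, $e^n_\nu$ is $j$-expanding for all large $n$. By Lemma~\ref{l.discs}, $\tg_\nu^{nT}(O_\nu)$ contains a $j$-graph of radius $s_j$ at $e^n_\nu$ for all large $n$. Choose $n_\nu$ such that these two facts hold for all $n\geq n_\nu-\nu$, and such that $e^{n_\nu}_\nu$ is not $(j+1)$-expanding. Shift the chains by $n_\nu$. After passing to a subsequence, they converge to a chain $(e^n)\in K$, and $n_\nu$ is constant modulo $q$.

\medskip
\emph{First case: $e^n\in\Int G$ for some $0\leq n<L$.} Let $D\subset W^s(P)$, with $P\in\cP'$, be a disc which captures $e^n$. We have $D=g_j^{-p}(D')$ for some $p$, where $D'$ lies in a local stable manifold of $P$ whose forward orbit is inside $O_2$. This local stable manifold varies continuously under perturbations which are $C^1$-small on $O_2$. So the stable manifolds of the continuations of $P$ for $\tg_\nu$ contain discs $\tg_\nu^{-p}(D'_\nu)$ which converge uniformly to $D$.

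For large $\nu$, such a disc meets the $j$-graph at $e_\nu^{n_\nu+n}$. That graph lies in an iterate of $O_\nu$, which contradicts the choice of $O_\nu$.

\medskip
\emph{Second case: $e^n\notin\Int G$ for all $0\leq n<L$.} Let $x_\nu$ be the base point of $e_\nu^{n_\nu}$. The first $LT$ iterates of $x_\nu$ under $\tg_\nu$ include exactly $L/q$ marker times of the steered chain. By \eqref{e.O1}, at these times the limit orbit is outside $\overline{O_1}$. So, for large $\nu$, the orbit of $x_\nu$ is at these times in the region where $\beta_{j+1}=1$, and outside the walls of level $j+1$. At the other times, it is at a definite distance from the support of $h_{j+1}$.

We took $\tg_\nu$ as close as we wished to $g_{j+1}^\nu$. So we may assume that the orbits of $x_\nu$ under these two maps stay within $\theta\delta^\nu/2$ of each other for $LT$ iterates. By \eqref{e.scalar},
$$D(g^\nu_{j+1})^{LT}(x_\nu)\longrightarrow(1+\eps_{j+1}\theta)^{L/q}\,Dg_j^{LT}(z_0).$$
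By item 1 of Lemma~\ref{l.capture}, \eqref{e.c2} and \eqref{e.L}, the limit expands the cone $D\psi_{e^0}(0)\,\cC_{j+1}$ by at least $4$. So $e_\nu^{n_\nu}$ is $(j+1)$-expanding for large $\nu$. This contradicts the choice of $n_\nu$, and ends the induction.\hfill$\Box$

\subsection{End of the proof of Theorem~\ref{t.A}}

Shrink $\cV_d$ so that Proposition~\ref{p.steer} and Lemma~\ref{l.discs} apply on it. Let $\tg\in\cV_d$, and suppose that a non-empty open set $O\subset V^+_{\tg}$ is disjoint from $W^s(\cP_d,\tg)$. All the iterates of $O$ are then open sets disjoint from $W^s(\cP_d,\tg)$.

By Propositions~\ref{p.children} and~\ref{p.steer}, some iterate of $O$ contains uncountably many starting points $z_0$ of $d$-steered chains. By Proposition~\ref{p.induction}, the frames of each of these chains are eventually $d$-expanding. As $\cC_d=\RR^d$, the map $D\tg^{L_dT}$ expands all vectors by at least $2$ on the $\omega$-limit set of $z_0$ under $\tg^T$.

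An invariant compact set with this property is a finite union of periodic sources. An orbit which converges to a source is the orbit of that source, so $z_0$ is a periodic source. But there are only countably many sources. This contradiction shows that $W^s(\cP_d,\tg)$ meets every non-empty open subset of $V^+_{\tg}$.

The open set $\cV_d$ can be found arbitrarily close to any smooth $f\in\PH(V)$. We define $\cO(V)$ as the union of all the sets $\cV_d$ obtained in this way.\hfill$\Box$

\section{Finiteness of the quasi attractors: proof of Theorems~\ref{t.B} and~\ref{t.C}}\label{s.attractors}

\begin{demo}[Proof of Theorem~\ref{t.B}]
Let $Q\subset\Int V$ be a quasi attractor of $f\in\cO(V)$. It is the intersection of the closures of a decreasing sequence of attracting regions $U_l\subset V$. Each $U_l$ is an open subset of $V_f^+$, so it meets some $W^s(P_i)$, and therefore $\overline{U_l}$ contains $P_i$. One index $i$ occurs for infinitely many $l$, so $P_i\subset Q$. Distinct quasi attractors are disjoint, so there are at most $n$ of them. For the last assertion, take $V=M$.
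\end{demo}

\begin{demo}[Proof of Theorem~\ref{t.C}]
Fix a countable basis of open balls of $M$, and let $V$ range over the finite unions of their closures. Each set
$$\cO(V)\cup\big(\Diff^1(M)\setminus\overline{\PH(V)}\big)$$
is open and dense. Let $f$ belong to all of them and satisfy (G1) and (G2).

Let $\Lambda$ be an invariant compact set with a strong unstable bundle. This bundle extends to the maximal invariant set of any small neighborhood of $\Lambda$. So there is $V$ in our family with $\Lambda\subset\Int V$ and $f\in\PH(V)$, and hence $f\in\cO(V)$. Theorem~\ref{t.B} gives the first item.

If $\Lambda$ is a quasi attractor, it contains a periodic orbit, so it is a homoclinic class by (G1). By the first item, it lies in an attracting region $U$ containing no other quasi attractor. By (G2), $\omega(x)=\Lambda$ for generic $x\in U$. This is the second item.

For the third item, take $\Lambda=\Lambda_f(\overline U)$. It contains all the quasi attractors in $U$. These are finitely many, and the second item applies to each of them. We conclude by (G2).
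\end{demo}

\section{Removing the strong unstable direction}\label{s.end}

The strong unstable bundle is used for two purposes. It makes curves grow, so that each of them offers a choice between many futures. It also provides, through Lemma~\ref{l.flat}, a first almost straight curve of definite length in the orbit of every open set. All the remaining domination is created by the perturbation.

The second use seems to be the more serious one. Without a cone field, the iterates of an open set may be long but rough at every scale, and they may then pass between the balls of Section~\ref{s.random}. Our method says nothing in that case.

\begin{prob}
Let $\cU$ be a $C^1$-open set of diffeomorphisms with a common attracting region $U$, in which none of them has a sink. Does the conclusion of Theorem~\ref{t.A} hold for $V=\overline U$ on an open and dense subset of $\cU$?
\end{prob}

A positive answer would show that every $C^1$-generic diffeomorphism has a residual attractor, and that every residual attractor is a homoclinic class.

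The set $\cO(V)$ is $C^1$-open, so Theorems~\ref{t.A} and~\ref{t.B} hold on $C^r$-open sets for every $r$. Our perturbations, however, are only $C^1$-small.

\begin{prob}
For $r>1$, are the diffeomorphisms satisfying the conclusion of Theorem~\ref{t.A} $C^r$-dense in $\PH(V)\cap\Diff^r(M)$?
\end{prob}

\begin{thebibliography}{CPS}

\bibitem[BC]{BC} C. Bonatti and S. Crovisier, R\'ecurrence et g\'en\'ericit\'e, \emph{Invent. Math.} \textbf{158} (2004), 33--104.

\bibitem[BD]{BD} C. Bonatti and L. J. D\'\i az, On maximal transitive sets of generic diffeomorphisms, \emph{Publ. Math. IH\'ES} \textbf{96} (2002), 171--197.

\bibitem[BDV]{BDV} C. Bonatti, L. J. D\'\i az and M. Viana, \emph{Dynamics beyond uniform hyperbolicity}, Springer, 2005.

\bibitem[BLY]{BLY} C. Bonatti, M. Li and D. Yang, On the existence of attractors, \emph{Trans. Amer. Math. Soc.} \textbf{365} (2013), 1369--1391; arXiv:0904.4393.

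\bibitem[CPo]{CPo} S. Crovisier and R. Potrie, Robust transitivity versus trapping regions for partially hyperbolic diffeomorphisms, arXiv:2607.04496.

\bibitem[CPS]{CPS} S. Crovisier, R. Potrie and M. Sambarino, Finiteness of partially hyperbolic attractors with one-dimensional center, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{53} (2020); arXiv:1706.08684.

\bibitem[CPu]{CPu} S. Crovisier and E. Pujals, Essential hyperbolicity and homoclinic bifurcations: a dichotomy phenomenon/mechanism for diffeomorphisms, \emph{Invent. Math.} \textbf{201} (2015), 385--517.

\bibitem[EL]{EL} P. Erd\H{o}s and L. Lov\'asz, Problems and results on 3-chromatic hypergraphs and some related questions, in \emph{Infinite and finite sets}, North-Holland, 1975, 609--627.

\bibitem[Go]{Go} N. Gourmelon, Adapted metrics for dominated splittings, \emph{Ergodic Theory Dynam. Systems} \textbf{27} (2007), 1839--1849.

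\bibitem[H]{H} M. Hurley, Attractors: persistence, and density of their basins, \emph{Trans. Amer. Math. Soc.} \textbf{269} (1982), 247--271.

\bibitem[K]{K} A. Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms, \emph{Publ. Math. IH\'ES} \textbf{51} (1980), 137--173.

\bibitem[KM]{KM} A. Katok and L. Mendoza, Dynamical systems with nonuniformly hyperbolic behavior, supplement to A. Katok and B. Hasselblatt, \emph{Introduction to the modern theory of dynamical systems}, Cambridge University Press, 1995.

\bibitem[Mi]{Mi} V. M. Millionshchikov, Systems with integral separation are everywhere dense in the set of all linear systems of differential equations (Russian), \emph{Differ. Uravn.} \textbf{5} (1969), 1167--1170.

\bibitem[MP]{MP} C. Morales and M. J. Pacifico, Lyapunov stability of $\omega$-limit sets, \emph{Discrete Contin. Dyn. Syst.} \textbf{8} (2002), 671--674.

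\bibitem[N]{N} S. Newhouse, The abundance of wild hyperbolic sets and non-smooth stable sets for diffeomorphisms, \emph{Publ. Math. IH\'ES} \textbf{50} (1979), 101--151.

\bibitem[Po]{Po} R. Potrie, Wild Milnor attractors accumulated by lower dimensional dynamics, arXiv:1106.3741.

\bibitem[PS]{PS} E. Pujals and M. Sambarino, A sufficient condition for robustly minimal foliations, \emph{Ergodic Theory Dynam. Systems} \textbf{26} (2006), 281--289.

\bibitem[S]{S} W. M. Schmidt, On badly approximable numbers and certain games, \emph{Trans. Amer. Math. Soc.} \textbf{123} (1966), 178--199.

\bibitem[T]{T} R. Thom, \emph{Stabilit\'e structurelle et morphog\'en\`ese}, Benjamin, 1972.

\bibitem[Y]{Y} J. Yang, Lyapunov stable chain recurrent classes, arXiv:0712.0514.

\end{thebibliography}

\end{document}
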